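\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Cp}{cap}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Siu's theorem for $m$-subharmonic functions]{Lelong numbers of $m$-subharmonic functions and Siu's analyticity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Siu's analyticity theorem for $m$-subharmonic functions on a compact K\"ahler manifold of dimension $n$. Outside a set of Hausdorff dimension at most $2(n-m)$, the Lelong number exists and its upper level sets are analytic sets of codimension less than $m$. The bound $2(n-m)$ is optimal. We also show that the negative part of the complex Hessian is in $L^p$ for every $p<m$.
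\end{abstract}

\maketitle

\section{Introduction}

The singularities of plurisubharmonic functions are measured by their Lelong numbers. Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. For an upper semicontinuous function $\varphi$ on $M$, put
\begin{equation}\label{lelong}
\nu(\varphi,x)=\liminf_{r\to0}\frac{\sup_{B_r(x)}\varphi}{\log r},\qquad E_c(\varphi)=\{x:\nu(\varphi,x)\ge c\}.
\end{equation}
When $\varphi$ is quasi-plurisubharmonic (quasi-psh), Siu \cite{Siu} proved that $E_c(\varphi)$ is an analytic set for every $c>0$. This theorem links regularization to algebraic geometry. Demailly \cite{D92} showed that a closed positive $(1,1)$ current can be smoothed outside $E_c$ with a loss of positivity of order $c$, and analyticity of $E_c$ then allows an induction on the dimension.

We study the same sets for $m$-subharmonic functions, where $2\le m\le n-1$. For a real $(1,1)$ form $\alpha$, let $\lambda_1\ge\dots\ge\lambda_n$ be its eigenvalues with respect to $\omega$, and let $\sigma_k(\alpha)$ be their elementary symmetric functions. We write $\alpha\in\Gamma_m$ if $\sigma_1(\alpha),\dots,\sigma_m(\alpha)>0$, and we put $dd^c=\sqrt{-1}\partial\bar\partial$. Let $\theta$ be a smooth real $(1,1)$ form. A quasi-subharmonic function $\varphi\not\equiv-\infty$ is \emph{$(\theta,m)$-subharmonic} if
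\[
(\theta+dd^c\varphi)\wedge\alpha_1\wedge\dots\wedge\alpha_{m-1}\wedge\omega^{n-m}\ge0
\]
for all smooth forms $\alpha_i\in\Gamma_m$; see \cite{Blocki,LN}.

One sees already on $\mathbb C^n$ that Siu's theorem cannot hold word for word. The function $-|z|^{2-2n/m}$ is $m$-subharmonic, and a convergent sum of multiples of its translates has $\nu=+\infty$ on a dense set. Moreover, a logarithmic pole along a submanifold of codimension $m$ can be cut off (Proposition \ref{sharp}). The usual proofs do not apply either, since they rest on $L^2$ estimates for $\bar\partial$ with a plurisubharmonic weight.

The regularization of $m$-subharmonic functions has so far been developed without Lelong numbers. Lu and Nguyen \cite{LN} approximated $(\omega,m)$-subharmonic functions from above by smooth ones. Cheng and Xu \cite{CX} found a quantitative approximation of bounded functions when the bisectional curvature is nonnegative, and used it to prove H\"older continuity for complex Hessian equations. Xu \cite{Xu} removed the curvature assumption and raised the problem of treating unbounded functions in analogy with Demailly's theory. On the side of singularities, the densities of Harvey and Lawson \cite{HL} compare $\varphi$ with $-|z|^{2-2n/m}$ and do not detect logarithmic poles. The work closest to ours is that of Chu and McCleerey \cite{CM}. Given a complex submanifold of codimension less than $m$, they showed that $\varphi$ has at worst a logarithmic pole along it, and that the strength of the pole is constant.

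Our goal is to produce the subvarieties from the function. We will show that the failure of Siu's theorem is confined to real codimension $2m$. The proof has two ingredients:
\begin{enumerate}
\item (Approximation)\\ Find a quasi-psh function $v$ which is not much below $\varphi$ anywhere, and which is above $\varphi$ only on a set of small $\sigma_{m-1}$ mass.
\item (Comparison)\\ Show that $v$ and $\varphi$ have almost the same Lelong numbers, except on a set which is small in every dimension above $2(n-m)$.
\end{enumerate}

To state them, let $dV$ be the probability measure proportional to $\omega^n$, write $\omega_h=\omega+dd^ch$, and put
\[
\cH=\{h\in C^\infty(M):\ \tfrac12\omega+dd^ch\in\overline{\Gamma}_m,\ \ 0\le\sup\nolimits_Mh\le1\}.
\]

\begin{prop}
(Theorem \ref{approx}) For every $\eta\in(0,1)$ there is $K=K(n,\eta)$ with the following property. For each $h\in\cH$ there are $v\in C^\infty(M)$ and $\rho\in\cH$ such that $\omega_v\in\Gamma_m$, $\omega_v>-K\omega$, and
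\[
h+\eta\rho-1\le v\le1,\qquad \int_{\{v>h\}}\sigma_{m-1}(\omega_h)\,dV\le\eta.
\]
\end{prop}

The point is that $K$ does not depend on $h$, so the functions $v$ remain quasi-psh when $h$ converges to a singular function. We obtain $v$ by solving an equation for $\omega_v^m\wedge(\omega+K^{-1}\omega_v)^{n-m}$.

For the second ingredient, define the capacity $\Cp_\gamma(E)$ of a Borel set $E$ as the supremum of $\mu(E)$ over all Borel measures $\mu$ with $\mu(B_r(x))\le r^\gamma$ for all $x\in M$ and $r\le1$. By Frostman's lemma \cite[Theorem 8.8]{Mattila}, $\Cp_\gamma(E)=0$ implies $\dim_HE\le\gamma$.

\begin{prop}
(Proposition \ref{compare}) Let $\varphi$ be $(\theta,m)$-subharmonic, let $\gamma>2(n-m)$ and let $\eps>0$. There is a quasi-psh function $v$ such that $|\nu(\varphi,\cdot)-\nu(v,\cdot)|\le\eps$ outside a set $N$ with $\Cp_\gamma(N)\le\eps$.
\end{prop}

This comes from mean value inequalities for the forms $\omega_h^k$ with $k<m$. These forms are not positive. Their negative parts are controlled by a weak type estimate, which we prove with the same auxiliary equation. Letting $\eps\to0$ and applying Siu's theorem to the functions $v$, we arrive at the main result.

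\begin{thm}\label{main}
(Theorem \ref{final}) Let $(M,\omega)$ be a compact K\"ahler manifold, let $2\le m\le n-1$, and let $\varphi$ be $(\theta,m)$-subharmonic. There is a set $N\subset M$ with $\dim_HN\le2(n-m)$ such that the following hold.
\begin{enumerate}
\item For $x\notin N$, the lower limit in \eqref{lelong} is a finite limit.
\item On each irreducible subvariety $V$ of codimension less than $m$, the function $\nu(\varphi,\cdot)$ is almost everywhere equal to a constant $\nu_V$.
\item For every $c>0$, the union $A_c$ of all such $V$ with $\nu_V\ge c$ is an analytic subset of $M$, and
\[
E_c(\varphi)\setminus N=A_c\setminus N.
\]
\end{enumerate}
The bound $2(n-m)$ is optimal on every $(M,\omega)$.
\end{thm}

Thus logarithmic poles of a fixed strength on any set of dimension greater than $2(n-m)$ force logarithmic poles along a compact subvariety. In particular, the dimension of $E_c$ is quantized.

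\begin{cor}
The Hausdorff dimension of $E_c(\varphi)$ is either at most $2(n-m)$ or an even integer. If $M$ has no proper subvariety of codimension less than $m$, then $\nu(\varphi,\cdot)=0$ outside a set of dimension at most $2(n-m)$.
\end{cor}

The weak type estimate also shows that $dd^c\varphi\ge-f\omega$ with $f\in L^p$ for all $p<m$ (Corollary \ref{Lp}). Our proof uses the compactness of $M$ and the closedness of $\omega$ through the integrals of $\sigma_k$. We do not prove a local version of Theorem \ref{main}.

Several ideas are borrowed. Chen, Nie and Xu \cite{CNX} multiplied by powers of $x+K$ to pass from a Hessian equation to an equation of degree $n$. They did so to prove numerical criteria on projective manifolds; see \cite{FLZZ} for the K\"ahler case of those criteria. Comparison with the solution of an auxiliary equation follows Guo, Phong and Tong \cite{GPT}. Integrating mixed terms against a solution with a well chosen right hand side follows Chiose \cite{Chiose} and Popovici \cite{Pop}. Our mean value inequality is modeled on the Lelong--Jensen formula \cite{Dbook} and on Michael and Simon \cite{MS}.

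In Section 2 we construct the approximations and prove the weak type estimate. In Section 3 we compare Lelong numbers, prove Theorem \ref{main}, and give the example showing that it is sharp.

\section{Approximation using an auxiliary equation}

In this section $C$ and $c$ are positive constants depending only on $n$, except in the proof of Proposition \ref{solve}. For a Hermitian matrix or a real $(1,1)$ form, put
\[
\lambda_-=\max(-\lambda_n,0),\qquad s=\lambda_m+\dots+\lambda_n,\qquad q_k=\sigma_k/\sigma_{k-1}.
\]
By Stokes' theorem, for every constant $t$ and every smooth $v$,
\begin{equation}\label{stokes}
\int_M\sigma_k(t\omega+dd^cv)\,dV=\binom nkt^k,\qquad 0\le k\le n.
\end{equation}
We will prove the following theorem.

\begin{thm}\label{approx}
Let $h\in\cH$ and $\tau=\sigma_{m-1}(\omega_h)$.

$(i)$ For every $K\ge1$ we have $\displaystyle\int_{\{s(\omega_h)>K\}}\tau\,dV\le C/K$.

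$(ii)$ For every $\eta\in(0,1)$ there are $K=K(n,\eta)$, $v\in C^\infty(M)$ and $\rho\in\cH$ such that $\omega_v\in\Gamma_m$, $\omega_v>-K\omega$, and
\[
h+\eta\rho-1\le v\le1,\qquad\int_{\{v>h\}}\tau\,dV\le\eta.
\]
\end{thm}

We use the following standard facts \cite{Garding,HS}. The Hermitian matrices in $\Gamma_k$ form a convex cone, which is stable under adding a semipositive matrix. On this cone $\log\sigma_k$ and $q_k$ are concave and increasing, so $q_k$ is superadditive. The polarization of $\sigma_k$ is nonnegative on $\Gamma_k$ (G\aa rding's inequality). Finally, if $\lambda\in\Gamma_k$, then the vector $(\lambda|i)$ obtained by deleting $\lambda_i$ is in $\Gamma_{k-1}$.

\begin{lem}\label{algebra}
Let $A,B\in\Gamma_m$, and let $\lambda_i$ be the eigenvalues of $A$.
\begin{enumerate}
\item $0<s\le n\lambda_m$, $\ |\lambda_i|\le n\lambda_m$ for $i\ge m$, and $\lambda_-^2\le C\lambda_{m-1}s$.
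\item $c\lambda_k\le q_k(A)\le C\lambda_k$ for $k<m$, and $q_m(A)\le C\lambda_m$.
\item $\sigma_m(A+B)\ge q_m(A)\prod_{k<m}\big(q_k(A)+q_k(B)\big)\ge q_m(A)\sigma_{m-1}(B)$.
\end{enumerate}
\end{lem}
\begin{proof}
Deleting the largest entries gives $(\lambda_m,\dots,\lambda_n)\in\Gamma_1$, which proves the first two assertions of (1). It also gives $(\lambda_{m-1},\dots,\lambda_n)\in\Gamma_2$, that is,
\[
2\lambda_{m-1}s+s^2>\sum_{i\ge m}\lambda_i^2.
\]
This proves the third assertion.

By (1), we have $\sigma_k\le C\lambda_1\cdots\lambda_k$ for $k\le m$. For $k<m$ we have $\sigma_k(\lambda|1)>0$, so $\sigma_k(\lambda)\ge\lambda_1\sigma_{k-1}(\lambda|1)$, and by induction $\sigma_k\ge\lambda_1\cdots\lambda_k$. This gives (2). For (3), write $\sigma_m=q_1\cdots q_m$ and use superadditivity.
\end{proof}

For $h\in\cH$, superadditivity gives $q_k(\omega_h)\ge q_k(\omega/2)\ge c$. Hence
\begin{equation}\label{lower}
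\sigma_k(\omega_h)\le C\sigma_{m-1}(\omega_h),\qquad0\le k\le m-1.
\end{equation}

Now we introduce the auxiliary operator. Let $K\ge1$. For a Hermitian matrix $A>-K$ with eigenvalues $a_1\ge\dots\ge a_n$, the matrix $Z=K-K^2(A+K)^{-1}$ has eigenvalues $z_i=Ka_i/(K+a_i)\le a_i$. Define
\[
\cC_K=\{A>-K:\ Z\in\Gamma_m\},\qquad P_K(A)=\sigma_m(z)\prod_i\Big(1+\frac{a_i}K\Big).
\]
Then $\cC_K\subset\Gamma_m$. Since $A\mapsto Z$ is concave and increasing for the order of matrices, $\cC_K$ is convex and $\log P_K$ is concave and increasing on it. Expanding the product gives $P_K=\sum_{k\ge m}\binom kmK^{m-k}\sigma_k$. So \eqref{stokes} implies
\begin{equation}\label{mass}
\int_MP_K(\omega_v)\,dV=P_K(\omega)=\binom nm\Big(1+\frac1K\Big)^{n-m}\in\Big[\binom nm,4^n\Big].
\end{equation}

The next lemma compares $P_K$ with $\sigma_m$ when $q_m$ is small.

\begin{lem}\label{near}
Let $A\in\cC_K$ and $q_m(A)\le\eps K$, where $0<\eps\le1$. Then
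\[
a_m\le C\sqrt\eps K,\qquad P_K(A)\le(1+C\sqrt\eps)\,\sigma_m(A).
\]
\end{lem}
\begin{proof}
We have $a_i-z_i=a_i^2/(K+a_i)$. Let $e\in\Gamma_m$ be the vector whose first $m$ entries are $1$ and whose other entries are $0$. Then $a\ge z+\frac{a_m^2}{K+a_m}e$ entrywise. Since $q_m(e)=1/m$, we get $a_m^2/(K+a_m)\le m\,q_m(A)$. This proves the first estimate.

Next let $y^i=(a_1,\dots,a_i,z_{i+1},\dots,z_n)\in\Gamma_m$ and $y'=(y^i|i)\in\Gamma_{m-1}$. We claim that
\begin{equation}\label{step}
\Big(1+\frac{a_i}K\Big)\sigma_m(y^{i-1})\le\Big(1+\frac{Ca_m}K\Big)\sigma_m(y^i).
\end{equation}
If $a_i\le0$, this follows from monotonicity. Suppose $a_i>0$. The left hand side equals $\sigma_m(y^i)+\frac{a_i}K\sigma_m(y')$, so we may assume that $\sigma_m(y')>0$. Then $y'\in\Gamma_m$, and its $m$-th largest entry is at most $a_m$. By Lemma \ref{algebra}(2) in dimension $n-1$,
\[
a_i\sigma_m(y')\le Ca_m\,a_i\sigma_{m-1}(y')\le Ca_m\sigma_m(y^i).
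\]
This proves \eqref{step}. Using it for $i=1,\dots,n$ gives the second estimate.
\end{proof}

The pointwise inequality behind Theorem \ref{approx}$(i)$ is the following.

\begin{lem}\label{mixed}
Let $A\in\cC_K$ and $B\in\Gamma_m$ with $s(B)\ge K$. If $\sigma_m(A+B)\le2^{m+1}P_K(A)$, then $P_K(A)\ge cK\sigma_{m-1}(B)$.
\end{lem}
\begin{proof}
It is enough to show that $\sigma_m(A+B)\ge cK\sigma_{m-1}(B)$. Let $\eps=\eps(n)$ be a small constant, chosen below. If $q_m(A)\ge\eps K$, we are done by Lemma \ref{algebra}(3).

Otherwise Lemma \ref{near} gives $a_m\le C\sqrt\eps K$ and $\sigma_m(A+B)\le C\sigma_m(A)$, with $C$ independent of $\eps$. Then Lemma \ref{algebra}(3) gives $q_k(B)\le Cq_k(A)$ for every $k<m$. Let $b_i$ be the eigenvalues of $B$ and put $\Pi=a_1\cdots a_{m-1}$. By Lemma \ref{algebra}(1) and (2),
\[
\sigma_{m-1}(B)\le C\Pi,\qquad K/n\le b_{m-1}\le Ca_{m-1},\qquad\lambda_-(B)\le nb_{m-1}.
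\]
Expand $\sigma_{m-1}(a|i)$ into monomials. Every monomial other than $\Pi$ has absolute value at most $C\Pi a_m/a_{m-1}$. So, with $\kappa=Ca_m/a_{m-1}$, we can write
\[
\sigma_{m-1}(a|i)=(1-\kappa)\Pi\,\mathbf 1_{\{i\ge m\}}+e_i,\qquad0\le e_i\le2\kappa\Pi.
\]
The bounds above give $\kappa\le C\sqrt\eps$ and $\kappa\lambda_-(B)\le C\sqrt\eps K$.

Choose a unitary frame in which $A$ is diagonal. Then $\sum_{i\ge m}B_{i\bar i}\ge s(B)$ and $B_{i\bar i}\ge-\lambda_-(B)$. By G\aa rding's inequality,
\[
\sigma_m(A+B)\ge\sum_i\sigma_{m-1}(a|i)B_{i\bar i}\ge\Pi\big((1-\kappa)K-2n\kappa\lambda_-(B)\big)\ge\tfrac12K\Pi,
\]
if $\eps$ is small enough. This finishes the proof.
\end{proof}

We also need to solve equations for $P_K$. Since the right hand side will depend on the unknown, we include the proof.

\begin{prop}\label{solve}
Let $H\in C^\infty(M\times\mathbb R)$ with $\partial_tH>0$. Suppose that $H(\cdot,t_-)<\log P_K(\omega)<H(\cdot,t_+)$ for two constants $t_\pm$. Then there is $v\in C^\infty(M)$ such that
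\[
\log P_K(\omega_v)=H(x,v),\qquad\omega_v\in\cC_K,\qquad t_-<v<t_+.
\]
\end{prop}
\begin{proof}
Fix $t_0\in(t_-,t_+)$ and join $H$ linearly to the function $\log P_K(\omega)+t-t_0$, for which $v=t_0$ is a solution. The hypotheses hold along this path. The linearized operator is invertible because $\partial_tH>0$. So we only need a priori estimates, and here constants may depend on $M,\omega,K,H$. The maximum principle gives $t_-<v<t_+$.

Consider the K\"ahler form $\chi=\omega_v+K\omega$ and its trace $S=\operatorname{tr}_\omega\chi$. The operator is
\[
\cF(\chi)=\log\sigma_m(K-K^2\chi^{-1})+\log\det(\chi/K).
\]
Work at a point where $\omega$ is the identity and $\chi$ is diagonal with entries $\chi_i$. The linearization is $Lf=\sum_i\cF^if_{i\bar i}$. Here $\cF^i=p_i+1/\chi_i$, where $p_i>0$ comes from the first term of $\cF$. Differentiating $\chi^{-1}$ twice and using the concavity of $\log\sigma_m$, we find for Hermitian $Y$ that
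\[
\cF''(Y,Y)\le-\sum_{i,j}\Big(\frac{p_i}{\chi_j}+\frac{p_j}{\chi_i}+\frac1{\chi_i\chi_j}\Big)|Y_{i\bar j}|^2.
\]
The coefficient is symmetric in $i,j$ and is at least $\cF^i/\chi_j$. Apply $\Delta=\operatorname{tr}_\omega dd^c$ to the equation and commute covariant derivatives. We get
\[
LS\ge\Delta\big(H(x,v)\big)+\sum_{i,j,k}\frac{\cF^i}{\chi_j}|\chi_{i\bar jk}|^2-C_0S\sum_i\cF^i.
\]
Since $\chi$ is closed, $|S_i|^2=|\sum_j\chi_{i\bar jj}|^2\le S\sum_j|\chi_{i\bar jj}|^2/\chi_j$. Therefore
\[
L\log S\ge S^{-1}\Delta\big(H(x,v)\big)-C_0\sum_i\cF^i.
\]
We have $\Delta v\ge-n$ and $S\ge1$. The interpolation inequality $\sup|\nabla v|^2\le C\sup S$ then gives $\Delta(H(x,v))\ge-C\sup S$. By concavity,
\[
\sum_i\cF^i\big(K+\tfrac12-\chi_i\big)\ge\cF\big((K+\tfrac12)\omega\big)-\cF(\chi)\ge-C,
\]
so $L(-v)\ge\frac12\sum_i\cF^i-C$.

At a maximum point of $\log S-(2C_0+2)v$ we have $\sup S\le CS$, because $v$ is bounded. The inequalities above give $\sum_i\cF^i\le C$ at this point. By concavity again, $\cF(\chi+(K+1)\omega)\le C$ there. The numbers $z_i$ belonging to $\chi+(K+1)\omega$ are at least $1/2$. Hence $\det(\chi+(K+1)\omega)\le C$ at this point, and so $\sup S\le C$.

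Finally, $\sum z_i>0$ and $z_i<K$ imply $\chi_i=K^2/(K-z_i)>K/n$. The equation then bounds $\sigma_m(z)$ from below. Thus $\omega_v$ stays in a compact convex subset of $\cC_K$. The Evans--Krylov theorem in the form of \cite{TWWY} gives a $C^{2,\alpha}$ bound, and Schauder theory gives the higher estimates.
\end{proof}

We can now prove the theorem stated at the beginning of this section.

\begin{proof}[Proof of Theorem \ref{approx}]
$(i)$ Let $\Omega=\{s(\omega_h)>K\}$ and $e=\int_\Omega\tau\,dV$. We may assume that $e>0$. By smoothing $\mathbf 1_\Omega\tau$ and normalizing, we find a smooth $G>0$ with
\[
G\le\frac{C\tau}e,\qquad\int_MG\,dV=P_K(\omega),\qquad\int_\Omega G\,dV\ge\frac34P_K(\omega).
\]
For $\kappa>0$, Proposition \ref{solve} gives a solution of $P_K(\omega_v)=e^{\kappa v}G$. Since $\Delta v\ge-n$, the function $v-\sup v$ is bounded in $L^1$ independently of $\kappa$. So $e^{\kappa(v-\sup v)}\to1$ in $L^1$ as $\kappa\to0$, and \eqref{mass} forces $e^{\kappa\sup v}\to1$. For small $\kappa$ we therefore have
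\[
P_K(\omega_v)\le2G,\qquad\int_\Omega P_K(\omega_v)\,dV\ge\frac12\binom nm.
\]
On the other hand, $\int_M\sigma_m(\omega_v+\omega_h)\,dV=2^m\binom nm$. Hence at some point of $\Omega$ we have $\sigma_m(\omega_v+\omega_h)\le2^{m+1}P_K(\omega_v)$. At this point Lemma \ref{mixed} gives $cK\tau\le2G\le C\tau/e$. Thus $e\le C/K$.

$(ii)$ By \eqref{lower}, $\tau\ge c$. Choose $R=R(n,\eta)$ with $R\tau>4^n$ and $R\ge4^n/\eta$. For large $K$, put $g(t)=2/(1+K^{-t})$ and solve
\[
P_K(\omega_v)=R\,\tau\,g(v-h),\qquad\omega_v\in\cC_K.
\]
Proposition \ref{solve} applies with $t_+=1$, so $v\le1$. Since $g>1$ on $(0,\infty)$, \eqref{mass} gives $\int_{\{v>h\}}\tau\,dV\le\eta$. It remains to bound $v$ from below.

Where $q_m(\omega_v)\le\sqrt K$, Lemma \ref{near} gives $P_K(\omega_v)\le(1+CK^{-1/4})\sigma_m(\omega_v)$. Where $q_m(\omega_v)>\sqrt K$, Lemma \ref{algebra}(3) gives
\[
P_K(\omega_v)\le2R\tau\le2RK^{-1/2}\sigma_m(\omega_v+\omega_h).
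\]
By \eqref{stokes} and \eqref{mass}, the integral of $\sigma_m(\omega_v)$ is at most that of $P_K(\omega_v)$. Therefore
\[
\int_M(\sigma_m-P_K)^+(\omega_v)\,dV\le\int_M(P_K-\sigma_m)^+(\omega_v)\,dV\le C\big(K^{-1/4}+RK^{-1/2}\big).
\]
On the compact set $F=\{v\le h-1\}$ we have $P_K(\omega_v)\le2R\tau/K$. So we can fix $K=K(n,\eta)$ such that
\[
\int_F\sigma_m(\omega_v)\,dV<\binom nm\Big(\frac\eta2\Big)^m.
\]
Choose a smooth $G>0$ with $G>\sigma_m(\omega_v)$ on $F$ and $\int_MG\,dV=\binom nm(\eta/2)^m$. By the theorem of Dinew and Ko\l odziej \cite{DK}, there is a smooth $\rho$ with
\[
\sigma_m(\tfrac12\omega+dd^c\rho)=\eta^{-m}G,\qquad\tfrac12\omega+dd^c\rho\in\Gamma_m,\qquad\sup\rho=0.
\]
At a maximum point of $h+\eta\rho-v$ we have
\[
\omega_v\ge(\tfrac12\omega+dd^ch)+\eta(\tfrac12\omega+dd^c\rho),
\]
and hence $\sigma_m(\omega_v)\ge G$. This point is therefore not in $F$, and the maximum is less than $1$.
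\end{proof}

To pass to singular functions, choose $A>0$ with $\theta\le A\omega$. If $\varphi$ is $(\theta,m)$-subharmonic, then $\varphi/(2A)$ is $(\omega/2,m)$-subharmonic. From now on we may therefore assume that
\begin{equation}\label{normal}
\varphi\text{ is }(\omega/2,m)\text{-subharmonic},\qquad\sup\nolimits_M\varphi=0.
\end{equation}
By \cite{LN}, such a function is the decreasing limit of a sequence in $\cH$.

\begin{cor}\label{Lp}
Every $(\theta,m)$-subharmonic function satisfies $dd^c\varphi\ge-f\omega$ for some $f\in\bigcap_{p<m}L^p(M)$.
\end{cor}
\begin{proof}
Let $h\in\cH$ and $p=m-1+t$ with $0<t<1$. Lemma \ref{algebra} applied to $\omega_h$ gives $\lambda_-^p\le C\lambda_{m-1}^{m-1}s^t\le C\tau s^t$. By Theorem \ref{approx}$(i)$, the integral of $\tau s^t$ is bounded independently of $h$. Now let $h$ decrease to $\varphi$ and take a weak limit of $1+\lambda_-(\omega_h)$.
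\end{proof}

One cannot take $p=m$, as a cutoff of $-|z|^{2-2n/m}$ on a flat torus shows.

\section{Mean value inequalities and analyticity}

Next we turn the integral information of Theorem \ref{approx} into information at a point. Since $\Cp_\gamma$ decreases in $\gamma$, it is enough to consider $2(n-m)<\gamma\le2(n-m)+2$. Fix such a $\gamma$ and put
\[
\beta=\frac{\gamma-2(n-m)}{2m+4}.
\]
Constants may now depend on $(M,\omega)$ and $\gamma$. We scale the distance $d$ so that it equals $|z-w|$ for the metric $dd^c|z|^2$, and we fix a small radius $r_0<1/2$. We write $\avg_E$ for the mean over $E$, and we omit $dV$ from integrals.

Let $h\in\cH$ and $x\in M$. Unless stated otherwise, $\sigma_k$, $\lambda_i$ and $s$ refer to $\omega_h$, and $B_r=B_r(x)$. Define
\begin{align*}
D(r)&=\max_{0\le k<m}r^{-2(n-k)}\int_{B_r}\sigma_k,\\
b(r)&=r^{-2(n-m)}\int_{B_r}\sigma_m+r^{-2(n-m+1)-2m\beta}\int_{B_r\cap\{s>r^{2\beta-2}\}}\sigma_{m-1},\\
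W_h(x)&=\int_0^{r_0}r^{-\beta}\,b(r)\,\frac{dr}r.
\end{align*}
The potential $W_h$ will single out the exceptional points. Let $\mu$ be any measure as in the definition of $\Cp_\gamma$. By Fubini's theorem, \eqref{stokes} and Theorem \ref{approx}$(i)$,
\begin{equation}\label{wolff}
\int_MW_h\,d\mu\le C\int_0^1r^{\gamma-2(n-m)-(2m+3)\beta}\,\frac{dr}r\le C.
\end{equation}

For $0\le k<m$, let $L_kf=S_k^{i\bar j}f_{i\bar j}$ be the linearization of $\sigma_{k+1}$ at $\omega_h$. The matrix $S_k$ has eigenvalues $\sigma_k(\lambda|i)>0$ and trace $(n-k)\sigma_k$. The operator $L_k$ is symmetric, because $(L_kf)\,\omega^n$ is a constant multiple of $dd^cf\wedge\omega_h^k\wedge\omega^{n-k-1}$. For $0\le k\le m$, put
\[
I_k(f,r)=r^{-2(n-k)}\int_Mf\,\Big(1-\frac{d(x,\cdot)^2}{r^2}\Big)_+^2\,\sigma_k.
\]

\begin{lem}\label{mono}
Let $0\le k<m$ and $f\in C^2(M)$ with $0\le f\le1$. Suppose that $L_kf\ge-F\sigma_{k+1}$, where $F\ge0$. Then for $r\le r_0$,
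\[
r\,\partial_rI_k(f,r)\ge-C\big(I_{k+1}(F,r)+r^\beta D(r)+b(r)\big).
\]
\end{lem}
\begin{proof}
Write $d=d(x,\cdot)$, $t=d^2/r^2$ and $\Phi=\frac13(1-t)_+^3$. We have $|\partial d^2|^2=d^2$, and $dd^cd^2\ge(1-Cr)\omega$ on $B_r$. With the convention $\sigma_{-1}=0$, the eigenvalues of $S_k$ satisfy
\[
\sigma_k(\lambda|i)=\sigma_k-\lambda_i\sigma_{k-1}(\lambda|i)\le\sigma_k+C\lambda_-\sigma_{k-1}.
\]
Hence
\[
r^2L_k\Phi\le\big(2t(1-t)_+-(n-k)(1-t)_+^2\big)\sigma_k+C\,\mathbf 1_{B_r}\big(r\sigma_k+\lambda_-\sigma_{k-1}\big).
\]
The first bracket equals $\frac12r^{2(n-k)}\,r\partial_r\big(r^{-2(n-k)}(1-t)_+^2\big)$. Multiplying by $f$ and using the symmetry of $L_k$, we get
\[
r\,\partial_rI_k(f,r)\ge2r^{-2(n-k-1)}\int_M\Phi\,L_kf-Cr^{-2(n-k)}\int_{B_r}\big(r\sigma_k+\lambda_-\sigma_{k-1}\big).
\]
The first term on the right is at least $-I_{k+1}(F,r)$, and the term $r\sigma_k$ contributes at most $CrD(r)$.

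It remains to estimate $\lambda_-\sigma_{k-1}$ for $k\ge1$. We use Lemma \ref{algebra}. Where $s\le r^{2\beta-2}$, we have $\lambda_-\le C\sqrt{\lambda_ks}\le Cr^\beta(\lambda_k+r^{-2})$. So
\[
\lambda_-\sigma_{k-1}\le Cr^\beta(\sigma_k+r^{-2}\sigma_{k-1}),
\]
and this part contributes at most $Cr^\beta D(r)$. Where $s>r^{2\beta-2}$, we have $q_j\ge cr^{2\beta-2}$ for all $j<m$. So
\[
\lambda_-\sigma_{k-1}\le C\sigma_k\le Cr^{(2-2\beta)(m-1-k)}\sigma_{m-1},
\]
and this part contributes at most $Cb(r)$.
\end{proof}

The first consequence is that the densities are bounded and almost monotone wherever $W_h$ is bounded.

\begin{cor}\label{density}
Suppose that $W_h(x)\le\Lambda$, where $\Lambda\ge1$. For $0<r\le r_1\le r_0$ and $k<m$, we have $D(r)\le C\Lambda$ and
\begin{equation}\label{errors}
\int_0^{r_1}\big(t^\beta D(t)+b(t)\big)\frac{dt}t\le C\Lambda r_1^\beta,\qquad I_k(1,r)\le I_k(1,r_1)+C\Lambda r_1^\beta.
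\end{equation}
\end{cor}
\begin{proof}
The number $J=\sup_{t\le r_0}D(t)$ is finite because $h$ is smooth. The integral in \eqref{errors} is at most $C(J+\Lambda)r_1^\beta$. So Lemma \ref{mono} with $f=1$ and $F=0$ gives
\[
I_k(1,r)\le I_k(1,r_1)+C(J+\Lambda)r_1^\beta.
\]
For $t\le r_1/2$ we have $D(t)\le C\max_{k<m}I_k(1,2t)$. By \eqref{stokes}, $I_k(1,r_1)\le Cr_1^{-2n}$, and $D(t)\le Cr_1^{-2n}$ for $t\ge r_1/2$. Hence $J\le Cr_1^{-2n}+C(J+\Lambda)r_1^\beta$. Using this for one sufficiently small $r_1$ gives $J\le C\Lambda$, and all the assertions follow.
\end{proof}

The second consequence is the main estimate of this section. It carries the smallness of $\{v>h\}$ down to exponentially small scales.

\begin{prop}\label{propagate}
Let $T\ge1$ and let $h\in\cH$ satisfy $h\ge-T$. Let $v\le1$ be smooth, with $\omega_v\in\Gamma_m$ and $\int_{\{v>h\}}\sigma_{m-1}\le\eta$. Suppose that $W_h(x)\le\Lambda$, where $\Lambda\ge1$. If $r_1\le r_0$ and $e^{-T}\le r\le r_1/2$, then
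\[
\avg_{B_r(x)}(v-h)^+\le CT\big(r_1^{-2n}\eta+\Lambda r_1^\beta\big)^{\frac1{m+2}}.
\]
\end{prop}
\begin{proof}
Put $u=(v-h)^+/(2T)\in[0,1]$ and $f_k=u^{m+2-k}$. For $k<m$ the function $f_k$ is $C^2$. By G\aa rding's inequality,
\[
L_k(v-h)=S_k^{i\bar j}(\omega_v-\omega_h)_{i\bar j}\ge-(k+1)\sigma_{k+1}.
\]
Since $f_k$ is a convex increasing function of $v-h$, it follows that
\[
L_kf_k\ge-\frac CTf_{k+1}\sigma_{k+1}.
\]
Let $Y_k=\sup\{I_k(f_k,t):e^{-T}\le t\le r_1\}$ and $\delta=r_1^{-2n}\eta+\Lambda r_1^\beta$. By \eqref{lower}, $I_k(f_k,r_1)\le Cr_1^{-2n}\eta$ for $k<m$.

Now integrate Lemma \ref{mono} with respect to $dt/t$. The interval $[e^{-T},r_1]$ has measure at most $T$, which cancels the factor $1/T$ above. Using \eqref{errors}, we get
\[
Y_k\le C\delta+CY_{k+1},\qquad0\le k\le m-2.
\]
For $k=m-1$ we use $I_m(f_m,t)\le b(t)$ instead, and get $Y_{m-1}\le C\delta$. Hence $Y_0\le C\delta$. Finally, $\avg_{B_r}u^{m+2}\le CI_0(f_0,2r)$, and we conclude by H\"older's inequality.
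\end{proof}

To relate the density $I_1$ to Lelong numbers we need a linear lemma.

\begin{lem}\label{green}
Let $\psi$ be quasi-subharmonic, with $0\le\sup\psi\le1$ and $\mu_\psi=n+\Delta\psi\ge0$. Suppose that $\mu_\psi(B_r(x))\le\Lambda r^{2n-2}$ for all $r\le r_0$, where $\Lambda\ge1$. Put $I(r)=r^{2-2n}\int(1-d(x,\cdot)^2/r^2)_+^2\,d\mu_\psi$. Then for $r\le r_0/2$, both $\sup_{B_r(x)}\psi$ and $\avg_{B_r(x)}\psi$ are equal to
\[
-c_0\int_r^{r_0}I(t)\frac{dt}t+O(\Lambda),
\]
where $c_0>0$ and the implied constant depend only on $(M,\omega)$.
\end{lem}
\begin{proof}
We have $\psi(y)=\int_M\psi-\int_MG(y,\cdot)\,d\mu_\psi$ and $|\int_M\psi|\le C$. The Green function satisfies $G=c_1d^{2-2n}+O(d^{3-2n})$ and $|\nabla G|\le Cd^{1-2n}$.

Let $y\in B_r(x)$. The integral of $G(y,\cdot)$ over $B_{2r}(x)$ is at least $-C$, and its mean over $y\in B_r(x)$ is at most $C\Lambda$. Summing over dyadic annuli, the integral over the complement of $B_{2r}(x)$ equals
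\[
c_1\int_{M\setminus B_{2r}(x)}d(x,\cdot)^{2-2n}\,d\mu_\psi+O(\Lambda).
\]
The integral $\int_r^{r_0}t^{2-2n}(1-d^2/t^2)_+^2\,dt/t$ equals $c_2d^{2-2n}+O(1)$ for $d\ge2r$, and it is $O(r^{2-2n})$ for $d<2r$. The lemma follows from Fubini's theorem, with $c_0=c_1/c_2$.
\end{proof}

Combining these estimates with Theorem \ref{approx}, we can compare Lelong numbers.

\begin{prop}\label{compare}
Let $\varphi$ be $(\theta,m)$-subharmonic, let $\gamma>2(n-m)$ and let $\eps>0$. There are a quasi-psh function $v$ and a Borel set $N$ with $\Cp_\gamma(N)\le\eps$ such that, for every $x\notin N$, the lower limit in \eqref{lelong} is a finite limit and
\[
|\nu(\varphi,x)-\nu(v,x)|\le\eps.
\]
\end{prop}
\begin{proof}
We may assume \eqref{normal}. For each integer $T\ge1$, apply \cite{LN} to $\max(\varphi,-T)$ to find $h_T\in\cH$ with
\begin{equation}\label{hT}
h_T\ge\max(\varphi,-T),\qquad\|h_T-\max(\varphi,-T)\|_{L^1}\le e^{-2nT}.
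\end{equation}
Let $\eta\in(0,1)$ be a constant to be chosen at the end. Let $v_T$ and $\rho_T$ be given by Theorem \ref{approx}$(ii)$ for $h=h_T$. The functions $v_T$ are $(K+1)\omega$-psh and bounded in $L^1$, with $K$ independent of $T$. After passing to a subsequence, they converge in $L^1$ to a quasi-psh function $v$. Along this subsequence, define
\[
N=\big\{x:\ \liminf_{T\to\infty}\big(W_{h_T}(x)+W_{\rho_T}(x)\big)\ge\Lambda\big\}.
\]
By \eqref{wolff} and Fatou's lemma, $\Cp_\gamma(N)\le C/\Lambda$. We fix $\Lambda\ge1$, independently of $\eta$, so that this is at most $\eps$.

Let $x\notin N$. From now on, $T$ runs through a further subsequence along which $W_{h_T}(x)+W_{\rho_T}(x)\le\Lambda$.

We first show that the Lelong number exists. The measures $\sigma_1(\omega_{h_T})\,dV$ converge weakly to $\mu_\varphi$. So Corollary \ref{density} passes to the limit and gives
\[
\mu_\varphi(B_r)\le C\Lambda r^{2n-2},\qquad I(r)\le I(r_1)+C\Lambda r_1^\beta\quad(r\le r_1),
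\]
where $I$ is the density of $\varphi$ defined in Lemma \ref{green}. Hence $I(r)$ has a limit as $r\to0$. Apply Lemma \ref{green} to $\varphi$ and to $\rho_T$. We find a constant $Q=C\Lambda\ge1$ such that
\begin{equation}\label{slope}
\nu:=\lim_{r\to0}\frac{\sup_{B_r}\varphi}{\log r}=\lim_{r\to0}\frac{\avg_{B_r}\varphi}{\log r}\le Q,\qquad\avg_{B_r}\rho_T\ge Q\log r\quad(r\le r_0/2).
\end{equation}

Next we bound $\nu(v,x)$ from above. Since $v_T\ge\varphi+\eta\rho_T-1$, we get in the limit
\[
\avg_{B_r}v\ge\avg_{B_r}\varphi+\eta Q\log r-1.
\]
Dividing by $\log r<0$ gives $\nu(v,x)\le\nu+\eta Q$.

For the lower bound, take $r=e^{-T/Q}\ge e^{-T}$, so that $-T=Q\log r\le\nu\log r$. By \eqref{hT} and \eqref{slope}, $\avg_{B_r}h_T\le(\nu-o(1))\log r$ as $T\to\infty$. Proposition \ref{propagate} then gives
\begin{equation}\label{deep}
\avg_{B_r}v_T\le(\nu-\delta-o(1))\log r,\qquad\delta=CQ\big(r_1^{-2n}\eta+\Lambda r_1^\beta\big)^{\frac1{m+2}}.
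\end{equation}
Here we finally use that $v_T$ is quasi-psh. In a coordinate ball centered at $x$, add a local potential of $(K+1)\omega$ to $v_T$ so as to get a negative psh function. Its supremum over $\{|z|<t\}$ is convex in $\log t$. By this convexity, the $L^1$ bound and Harnack's inequality, that supremum differs from $\avg_{B_t}v_T$ by at most a constant $C_K$ independent of $t\le r_0$ and of $T$. Therefore, enlarging $C_K$,
\[
\avg_{B_t}v_T\le\frac{\log t}{\log r}\avg_{B_r}v_T+C_K,\qquad r\le t\le r_0.
\]
Fix $t$, insert \eqref{deep}, and let $T\to\infty$. We obtain $\avg_{B_t}v\le(\nu-\delta)\log t+C_K$. Hence $\nu(v,x)\ge\nu-\delta$.

The constants $\Lambda$ and $Q$ do not depend on $\eta$ or on $x$. So we can choose first $r_1$ and then $\eta$ such that $\delta\le\eps$ and $\eta Q\le\eps$.
\end{proof}

We are now ready to prove analyticity.

\begin{thm}\label{final}
Let $\varphi$ be $(\theta,m)$-subharmonic on $(M,\omega)$. There is a set $N$ with $\dim_HN\le2(n-m)$ for which assertions (1), (2) and (3) of Theorem \ref{main} hold.
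\end{thm}
\begin{proof}
Let $V$ be an irreducible subvariety of dimension $p\ge n-m+1$, and let $\mu_V$ be its volume measure, normalized to have mass one. Lelong's monotonicity formula \cite{Dbook}, used in finitely many charts, gives $\mu_V(B_r(x))\le C_1r^{2p}$. Here $C_1$ depends on $(M,\omega)$ but not on $V$. Hence
\begin{equation}\label{uniform}
\mu_V(E)\le C_1\Cp_\gamma(E)\qquad\text{for }\gamma\le2(n-m)+2.
\end{equation}

Apply Proposition \ref{compare} with $\gamma_j=2(n-m)+1/j$ and $\eps_j=2^{-j}/C_1$. We get functions $v_j$ and sets $N_j$. Put $N'=\bigcap_J\bigcup_{j\ge J}N_j$. Then $\Cp_\gamma(N')=0$ for every $\gamma>2(n-m)$, so $\dim_HN'\le2(n-m)$. For $x\notin N'$, assertion (1) holds and
\begin{equation}\label{limit}
|\nu(\varphi,x)-\nu(v_j,x)|\le\eps_j\qquad\text{for all large }j.
\end{equation}

By Siu's theorem, $\nu(v_j,\cdot)$ is equal $\mu_V$-almost everywhere to its minimum $\nu_{V,j}$ on $V$. By \eqref{uniform}, $\mu_V(N')=0$. So \eqref{limit} shows that $\nu(\varphi,\cdot)$ is almost everywhere equal to $\nu_V:=\lim_j\nu_{V,j}$. This proves (2). Moreover, \eqref{uniform} gives $\mu_V(N_j)<1$ for every $j$. It follows that
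\begin{equation}\label{generic}
|\nu_V-\nu_{V,j}|\le\eps_j\qquad\text{for all $j$ and all $V$}.
\end{equation}

For $c>0$ and $J\ge1$, define
\[
Z_J(c)=\bigcap_{j\ge J}\{x:\ \nu(v_j,x)\ge c-\eps_j\}.
\]
This is an analytic set, again by Siu's theorem. By \eqref{generic}, an irreducible subvariety $V$ of codimension less than $m$ lies in $Z_J(c)$ if and only if $\nu_V\ge c$. Thus, for every $J$, the set $A_c$ is the union of the irreducible components of $Z_J(c)$ of codimension less than $m$. In particular $A_c$ is analytic. By \eqref{limit},
\[
E_c(\varphi)\setminus N'=\bigcup_JZ_J(c)\setminus N'.
\]

Let $N$ be the union of $N'$ and of all irreducible components of codimension at least $m$ of the sets $Z_J(c)$, with $J\ge1$ and $c$ rational. Then $\dim_HN\le2(n-m)$, and $E_c(\varphi)\setminus N=A_c\setminus N$ for rational $c$.

For real $c$, we have $E_c=\bigcap_{c'<c}E_{c'}$. We also have $A_c=\bigcap_{c'<c}A_{c'}$. Indeed, the analytic sets $A_{c'}$ decrease and so stabilize as $c'\uparrow c$, and each component $V$ of the stable set satisfies $\nu_V\ge c'$ for all $c'<c$. This proves (3).
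\end{proof}

It remains to see that the bound on the exceptional set cannot be lowered. Compare \cite{CM} for the role of codimension $m$.

\begin{prop}\label{sharp}
On every $(M,\omega)$ there are a constant $A>0$ and an $(A\omega,m)$-subharmonic function $\varphi$ such that $E_1(\varphi)$ is a closed ball in a local complex submanifold of codimension $m$. This set does not agree with any analytic set outside a set of dimension less than $2(n-m)$.
\end{prop}
\begin{proof}
Take a coordinate ball with coordinates $(z',z'')\in\mathbb C^m\times\mathbb C^{n-m}$, and let $V=\{z'=0\}$. Let $a\ge0$ and $\chi$ be smooth functions with compact support in this ball, with $\chi=1$ near the support of $a$. Put
\[
\varphi=a\log|z'|+\chi^2|z'|^{1/2}.
\]
Since $m\ge2$, the function $\varphi$ is in $W^{2,1}$, so it is enough to compute away from $V$.

Because $\log|z'|$ is psh, we have $dd^c(a\log|z'|)\ge-C|z'|^{-1}\omega$. The identity
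\[
dd^c(\chi^2e^\psi)=e^\psi\big(\chi^2dd^c\psi+\sqrt{-1}\,\xi\wedge\bar\xi+2\chi\,dd^c\chi-2\sqrt{-1}\,\partial\chi\wedge\bar\partial\chi\big),
\]
where $\xi=\chi\,\partial\psi+2\partial\chi$ and $\psi=\frac12\log|z'|$, gives $dd^c(\chi^2|z'|^{1/2})\ge-C\omega$. Near the support of $a$ we have the better bound
\[
dd^c|z'|^{1/2}\ge\tfrac1{16}|z'|^{-3/2}\,dd^c|z'|^2.
\]
The form $dd^c|z'|^2$ is semipositive of rank $m$, so it lies in the open cone $\Gamma_m$. Thus $dd^c|z'|^2-c\,\omega\in\Gamma_m$ on the support of $a$, for some $c>0$. Since $|z'|^{-3/2}$ dominates $|z'|^{-1}$ near $V$, we get $A\omega+dd^c\varphi\in\Gamma_m$ for large $A$.

The quasi-subharmonic representative of $\varphi$ has $\nu(\varphi,\cdot)=a$ on $V$ and $\nu(\varphi,\cdot)=0$ elsewhere. Choose $a$ so that $V\cap\{a\ge1\}$ is a closed ball in $V$. An analytic set which contains almost all of this ball contains all of $V$, by the identity theorem. It therefore differs from $E_1(\varphi)$ on a set of dimension at least $2(n-m)$.
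\end{proof}

\end{document}
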